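\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SAS}{\textsc{SmoothAndShrink}}
\newcommand{\Shrink}{\textnormal{\textsc{Shrink}}}

\title{Second-order methods with higher-order rates\\ for convex-concave min-max optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Methods that use $p$ derivatives solve convex-concave min-max problems with $p^{th}$-order smoothness in $O(\eps^{-2/(3p-1)})$ iterations, but for $p\ge4$ each iteration is itself a nonlinear problem of high degree. We show that gradients and Hessians suffice for every $p$. In dimension $n$, a randomized method reaches accuracy $\eps$ with $\tilde O(n^{1/3}\eps^{-2/(3p-1)})$ second-order oracle calls and affine subproblems. In particular, every convex or convex-concave polynomial of fixed degree can be optimized to high accuracy with $\tilde O(n^{1/3})$ calls. No exponent below $1/3$ works for all $p$: randomized methods need $n^{1/3-O(1/p)}$ calls, and deterministic methods need $\Omega(n)$. The main tool is a new concentration inequality for Hessians of convex polynomials.
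\end{abstract}

\section{Introduction}
This paper concerns the min-max problem
\begin{equation}\label{eq:minmax}
\min_{x\in\mathcal X}\max_{y\in\mathcal Y} g(x,y),
\end{equation}
where $g$ is convex-concave in $n$ variables in total and has a Lipschitz $p^{th}$ derivative. Convex minimization is the case in which $y$ is absent.

Bullins and Lai \cite{BL} extended Mirror Prox \cite{Nem} and the second-order method of Monteiro and Svaiter \cite{MS} to every order $p$, obtaining $O(\eps^{-2/(p+1)})$ iterations. Their iteration calls an oracle for a $p^{th}$-order equation, which they implemented for $p=2$. This left two questions: how many iterations are needed, and what does an iteration cost when $p$ is large?

The first question has now been answered. The optimal dimension-free count is $\Theta(\eps^{-2/(3p-1)})$ \cite{HZ,XZ,JY,Chen,Li}. The second is understood for $p\le3$, where logarithmically many Hessians and linear systems per iteration suffice \cite{superfast,AW}. For $p\ge4$, the optimal methods read the derivative tensors and pass a polynomial subproblem to a general solver. A cutting-plane solver takes $\tilde O(n)$ steps, which is what it would have taken on the original problem.

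\paragraph{Contributions.}
For every $p$, we attain the optimal $p^{th}$-order rate with gradients and Hessians alone, at an overhead of $\tilde O(n^{1/3})$. For polynomials this gives a high-accuracy method with $\tilde O(n^{1/3})$ oracle calls in total. To our knowledge, no second-order bound sublinear in $n$ and polylogarithmic in accuracy and conditioning was known even for general convex quartics. We also prove that $1/3$ is the smallest exponent valid for all $p$, that an overhead polynomial in $n$ is unavoidable from $p=4$ on, and that randomization is necessary.

\medskip\noindent
Section~\ref{sec:prelims} contains definitions and related work, and Section~\ref{sec:results} states the results and the core algorithm. Section~\ref{sec:main} analyzes that algorithm. Section~\ref{sec:inst} builds the min-max method from it, and Section~\ref{sec:lower} proves the lower bounds.

\section{Preliminaries}\label{sec:prelims}
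Write $z=(x,y)\in\R^n$ and $F=(\nabla_xg,-\nabla_yg)$. Let $\Z$ be a closed convex set with normal cone $N_\Z$; in \eqref{eq:minmax}, $\Z=\mathcal X\times\mathcal Y$. A \emph{solution} is a zero of $F+N_\Z$. We write $\norm\cdot$ for the Euclidean norm and the induced multilinear norms, $\norm\cdot_F$ for the Frobenius norm, and $\norm h_P^2=h^\top Ph$. A \emph{second-order oracle} returns $g$, $\nabla g$ and $\nabla^2g$ at any point of $\R^n$.

\begin{assumption}\label{as}
The function $g$ is convex-concave on $\R^n$, and $\nabla^pg$ is $L_p$-Lipschitz on $\R^n$, where $p\ge2$. We are given $L_p$, an accuracy $\eps$, a point $z_{\rm in}\in\Z$ within a known distance $R$ of a solution, and a number
\[
\Lambda\ \ge\ n+\frac1\eps\Big(L_pR^{p+1}+\sum_{j=1}^pR^j\norm{\nabla^jg(z_{\rm in})}\Big).
\]
\end{assumption}

We fix $p$ and set $k=2p$. Positive constants $c,C$ depend only on $p$ and on any subscripts. We enlarge $\Lambda$, if necessary, beyond a sufficiently large constant. The symbol $\ell$ denotes a quantity $(\log\Lambda)^C$, and $\tilde O$ hides such factors. Constants and $\ell$ may change from line to line. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $\Lambda^Ce^{-q}$, where $q=\log^2\Lambda$. We use without further comment that this notion survives a union bound over $\Lambda^C$ events.

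We need three standard inequalities: Gaussian hypercontractivity \cite{Janson}, Pisier's inequality \cite{Pisier}, and the Burkholder--Doob inequality \cite{Burk}.
\begin{fact}\label{fact}
Let $\xi$ be a standard Gaussian vector and let $r\ge2$.
\begin{enumerate}
\item[(a)] A polynomial $\phi$ of degree at most $2k$ satisfies $\norm{\phi(\xi)}_{L_r}\le r^C\norm{\phi(\xi)}_{L_1}$.
\item[(b)] A $C^1$ map $H:\R^n\to\R^n$ satisfies $\norm{H(\xi)-\E H(\xi)}_{L_r}\le C\sqrt r\,\big\|\norm{\nabla H(\xi)}_F\big\|_{L_r}$.
\item[(c)] Martingale differences $d_t$ in a Hilbert space satisfy $\big\|\max_t\norm{\sum_{s\le t}d_s}\big\|_{L_r}\le Cr(\sum_t\norm{d_t}_{L_r}^2)^{1/2}$.
\end{enumerate}
\end{fact}

\subsection{Notion of convergence}
We call $z\in\Z$ an \emph{$\eps$-solution} if
\[
\inner{F(z),z-z'}\le\eps\qquad\text{for all }z'\in\Z\text{ with }\norm{z-z'}\le R.
\]
If $\Z=\mathcal X\times\mathcal Y$ has diameter at most $R$, then the duality gap of $z$ is at most $\eps$, because $g(x,y')-g(x',y)\le\inner{F(z),z-z'}$. If $\Z=\R^n$, the condition says that $\norm{\nabla g(z)}\le\eps/R$.

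\subsection{Polynomial-like functions and Gaussian smoothing}
\begin{definition}
A $C^2$ function $\psi:\R^n\to\R$ is \emph{polynomial-like} if $\psi(0)=0$, $\nabla\psi(0)=0$, and there is a polynomial $\tilde\psi$ of degree at most $k$ such that, for all $u$,
\[
\tfrac12\nabla^2\psi(u)\preceq\nabla^2\tilde\psi(u)\preceq2\nabla^2\psi(u),
\qquad \Lambda^{-C}I\preceq\nabla^2\psi(u)\preceq\Lambda^C(1+\norm u)^kI.
\]
\end{definition}
We take $\tilde\psi$ without constant or linear terms, so that $\psi/2\le\tilde\psi\le2\psi$. Let $D(u',u)=\psi(u')-\psi(u)-\inner{\nabla\psi(u),u'-u}$, and let $\norm\cdot_K$ be the norm with unit ball
\[
K=K(\psi)=\{u:\psi(u)+\psi(-u)\le1\}.
\]
In this norm $\psi$ is well behaved, however badly it is conditioned in the Euclidean norm.

\begin{lemma}\label{lem:poly}
Let $\psi$ be polynomial-like, $u,h\in\R^n$, $t\in\R$ and $\rho\ge1$.
\begin{enumerate}
\item[(a)] $D(u+th,u)\le C(t^2+|t|^k)D(u+h,u)$ and $\nabla^2\psi(u)[h,h]+D(u,u+h)\le CD(u+h,u)$.
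\item[(b)] If $\norm u_K\le\rho$, then $\nabla^2\psi(u)[h,h]\le C\rho^k\norm h_K^2$.
\item[(c)] If $\norm u_K\le\rho$, then $D(u+h,u)\ge c_\rho\min\{\norm h_K,\norm h_K^k\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The polynomial $\phi(s)=\nabla^2\tilde\psi(u+sh)[h,h]$ is nonnegative and has degree at most $k-2$. By equivalence of norms, its coefficients are bounded by $C\int_0^1(1-s)\phi(s)\,ds\le CD(u+h,u)$. This gives (a).

For (b), take $\norm h_K=1$. Then $D(u+h,u)\le\psi(u+h)+\psi(u-h)\le C\rho^k$ by (a) at base point $0$. Apply (a) once more.

For (c), convexity gives $\psi(v)+\psi(-v)\ge\norm v_K$ when $\norm v_K\ge1$, and then $\psi(v)\ge c\norm v_K$ by (a). Hence, when $\norm h_K$ equals a large enough constant $C_\rho$,
\[
D(u+h,u)+D(u-h,u)=\psi(u+h)+\psi(u-h)-2\psi(u)\ge1,
\]
and so $D(u+h,u)\ge c$. Extend this to longer $h$ by convexity and to shorter $h$ by (a).
\end{proof}

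For $P\succ0$ and $\xi\sim\mathcal N(0,P^{-1})$, define
\[
\psi_P(w)=\E\psi(w+\xi),\qquad |S|_P=\norm{P^{-1/2}SP^{-1/2}}_F,\qquad s_P(w)=|\nabla^2\psi_P(w)|_P .
\]
A \emph{sample of size $N$ at $w$} is the pair $(\hat G,\hat S)$ of averages of $\nabla\psi$ and $\nabla^2\psi$ over $N$ fresh independent points $w+\xi$. A \emph{batch} is a sample of a polylogarithmic size that we fix after Lemma~\ref{lem:sample}. The operation $\Shrink(w,P,\lambda)$ draws a batch at $w$ and returns
\[
P'=P+\frac{\hat S}{|\hat S|_P+\lambda}.
\]

\subsection{Related work}
\paragraph{Higher-order min-max methods.}
The rate $\eps^{-2/(3p-1)}$ was obtained by H.~Zhang et al.~\cite{HZ}, X.~Zhang et al.~\cite{XZ}, and Jiang and Yoon~\cite{JY}. Lower bounds for min-max problems appear in \cite{Chen,Li}. Our outer loop is a restarted variant of these anchored proximal methods, and its use of an extrapolated prediction is their idea. Antonakopoulos and Wright~\cite{AW} solve monotone equations with $\tilde O(\eps^{-1/4})$ Jacobians when $p=3$, as does concurrent work discussed there.

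\paragraph{Implementing tensor steps.}
Nesterov implemented third-order steps for convex minimization \cite{Nes} and then removed the third derivative \cite{superfast}. His linear rate for convex quartics \cite{quartic} depends on a condition number of the quartic form. Ahmadi, Chaudhry and Zhang~\cite{ACZ} define steps of any order through semidefinite programming. Structured objectives admit faster solvers, which we discuss in Section~\ref{sec:compare}.

\paragraph{Gaussian smoothing.}
Smoothing and higher-order acceleration give $\tilde O(n^{1/3}\eps^{-2/3})$ rounds of polynomially many queries for nonsmooth convex optimization \cite{BJLLS}. The same balance of parameters produces our exponent. Adding sampled Hessians to a Gaussian precision matrix is familiar from variational inference \cite{Khan} and bandit optimization \cite{LG}. Our potential argument follows accelerated stochastic methods \cite{CLO}, with a step-size search in the style of \cite{MS}.

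\section{Main results}\label{sec:results}
\begin{theorem}\label{thm:upper}
Under Assumption~\ref{as}, a randomized algorithm returns an $\eps$-solution with probability at least $1-1/\Lambda$ after
\[
\tilde O\bigg(n^{1/3}\Big(1+\Big(\frac{L_pR^{p+1}}{\eps}\Big)^{\frac2{3p-1}}\Big)\bigg)
\]
second-order oracle calls. In particular, $\tilde O(n^{1/3})$ calls suffice when $g$ is a polynomial of degree at most $p$.
\end{theorem}
We work in exact arithmetic. Per oracle call, the algorithm performs $O(1)$ matrix operations and solves $O(1)$ strongly monotone \emph{affine} variational inequalities over $\Z$ or its intersection with a ball. These are the usual subproblems of constrained Newton methods.

\begin{theorem}\label{thm:lower}
Let $4\le d\le p$ with $d$ even, and let $n$ be large. There are classes of convex polynomial minimization problems over a ball, with $L_p=0$ and $\Lambda\le n^C$, on which finding an $\eps$-solution requires
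\begin{enumerate}
\item at least $c\,n^{(d-3)/(3d+2)}$ second-order oracle calls for any randomized algorithm with success probability $2/3$, where the polynomials have degree $d$;
\item at least $\lfloor n/4\rfloor$ calls for any deterministic algorithm, where the polynomials have degree $4$.
\end{enumerate}
\end{theorem}

The upper bound rests on the following inequality.
\begin{theorem}\label{thm:conc}
If $f$ is a convex polynomial of degree at most $k$ on $\R^n$ and $\xi\sim\mathcal N(0,I)$, then
\[
\big(\E\norm{\nabla^2f(\xi)}_F^2\big)^{1/2}\le C(\log 2n)^{2k}\,\norm{\E\nabla^2f(\xi)}_F .
\]
\end{theorem}
Positive semidefiniteness alone does not imply this: for the matrix $\xi\xi^\top$ the two norms differ by a factor of order $\sqrt n$. The proof also uses the symmetry of the derivative tensors.

The core of our method is Algorithm~\ref{alg}. It approximates the zero of $\nabla\psi+\B$, where $\psi$ is polynomial-like and $\B$ is a known monotone affine map plus the normal cone of a closed convex set $\mathcal U\ni0$.

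\begin{algorithm}[h]
\caption{\SAS}\label{alg}
\begin{algorithmic}
\STATE \textbf{Input:} $\psi$, $\B$, a small constant $\delta$, and $\kappa=(\log\Lambda)^C$
\STATE $T=\kappa^2n^{1/3}$, \ $\mu=\kappa/T^3$, \ $w=v=0$, \ $\Gamma=\delta$, \ $P=P_0/\delta$ with $P_0$ from Lemma~\ref{lem:round}
\STATE \textbf{Notation:} $\gamma(\alpha)=\alpha\Gamma/(1-\alpha)$, \ $\hat w(\alpha)=w+\alpha(v-w)$, \ $u(0,G)=v$
\STATE \quad for $\alpha>0$, $u(\alpha,G)$ solves $0\in\mu P(u-v)+\gamma(\alpha)(G+\B(u))$
\STATE \quad $\hat\chi(\alpha)=\max\{T\alpha,\ T|\hat S|_P,\ \alpha\norm{u(\alpha,\hat G)-v}_P\}$, computed from a batch at $\hat w(\alpha)$
\WHILE{$\Gamma<1$}
\STATE \emph{Search:} if $\hat\chi(0)\ge\frac12$, set $\alpha=0$; otherwise bisect $[0,1/T]$ until $\hat\chi(\alpha)\in[\frac12,1]$
\STATE \emph{Move:} draw a new batch at $\hat w(\alpha)$; \ $u\gets u(\alpha,\hat G)$, \ $w\gets w+\alpha(u-w)$, \ $\Gamma\gets\Gamma+\gamma(\alpha)$
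\STATE \emph{Shrink:} $P'\gets\Shrink(w,P,1/T)$, \ $v\gets(P')^{-1}Pu$, \ $P\gets P'$
\ENDWHILE
\RETURN $w$
\end{algorithmic}
\end{algorithm}

\subsection{Interpreting the bounds}
Normalize the radius and the derivative bounds to be constants, and let $\eps=n^{-a}$. Cutting planes use $\tilde O(n)$ calls, and the method of \cite{AW} uses $\tilde O(n^{a/4})$. Theorem~\ref{thm:upper} gives $\tilde O(n^{1/3+2a/(3p-1)})$. For any fixed $a$, this exponent tends to $1/3$ as the order of smoothness grows. The exponent in Theorem~\ref{thm:lower} also tends to $1/3$, so Theorem~\ref{thm:upper} cannot hold for all $p$ with a smaller power of $n$.

We do not determine the best exponent for each fixed $p$, and we do not show that the two factors in Theorem~\ref{thm:upper} must multiply. Our upper bound uses the function $g$, and it remains open for general monotone operators.

\subsection{Explanation of the algorithm}
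We first find a Gaussian whose samples lie in $K$, up to logarithmic factors, and for which $K$ has radius $\tilde O(\sqrt n)$ when measured in standard deviations. Suppose $s_P(w)\le1/T$. Then the smoothed function is locally $O(1/T)$-smooth in this metric, and Theorem~\ref{thm:conc} shows that its gradient noise is $\tilde O(1/T)$. After $T$ accelerated steps of this kind the error is $\tilde O(n/T^3)$.

Suppose instead that $s_P(w)>1/T$. Theorem~\ref{thm:conc} now shows that a few sampled Hessians locate the curvature. Narrowing the Gaussian in those directions lowers the smoothed objective by $\Omega(1/T)$, so this case occurs only $O(T)$ times. Thus $T\approx n^{1/3}$ iterations give constant accuracy in $\norm\cdot_K$. Restarting gives high accuracy, and an outer proximal loop keeps each subproblem in a region where $g$ is close to a polynomial.

\subsection{Comparison to methods for $\ell_p$ regression}\label{sec:compare}
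For $\norm{Ax-b}_p^p$, high accuracy takes $\tilde O(m^{(p-2)/(3p-2)})$ linear systems, where $m$ is the number of rows \cite{AKPS}; see \cite{Bullins} for structured quartics. Lewis weights replace $m$ by the number of variables \cite{JLS}. These exponents are better than ours for fixed $p$, but the methods need the objective as an explicit sum of powers. Our restarts are a form of the iterative refinement of \cite{AKPS}, and Lemma~\ref{lem:round} is a black-box substitute for Lewis weights.

\section{\SAS{} guarantees}\label{sec:main}
\begin{lemma}\label{lem:main}
Fix constants $\rho\ge1$ and $\delta'>0$, and suppose that the zero $u^*$ of $\nabla\psi+\B$ satisfies $\norm{u^*}_K\le\rho$. For suitable $\delta$ and $\kappa$, w.h.p.\ Algorithm~\ref{alg} makes $\tilde O(n^{1/3})$ oracle calls to $\psi$ and returns $w\in\mathcal U$ with $\norm{w-u^*}_K\le\delta'$.
\end{lemma}
The proof uses two lemmas. The first depends on Theorem~\ref{thm:conc}, which is proved in Section~\ref{sec:conc}.

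\begin{lemma}\label{lem:sample}
Let $(\hat G,\hat S)$ be a sample of size $N\le\Lambda^C$ at $w$, and let $S=\nabla^2\psi_P(w)$.
\begin{enumerate}
\item[(a)] If $\norm h_P\le2$, then $cS\preceq\nabla^2\psi_P(w+h)\preceq CS$.
\item[(b)] $\norm{\hat G-\nabla\psi_P(w)}_{P^{-1}}+|\hat S-S|_P\le\ell s_P(w)/\sqrt N$, both in $L_q$ and w.h.p.
\item[(c)] If $P'\succeq P$, then $\psi_P(w)-\psi_{P'}(w)\ge c\tr\big((P^{-1}-P'^{-1})S\big)\ge0$.
\item[(d)] If $\psi_P(0)\le2$ and $\norm w_K\le\ell$, then w.h.p.\ $\hat S[h,h]\le\ell\norm h_K^2$ for all $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose coordinates in which $P=I$.

(a) Fix $b$ and let $\phi(\xi)=\nabla^2\tilde\psi(w+\xi)[b,b]\ge0$. A change of measure, Cauchy--Schwarz and Fact~\ref{fact}(a) give $\E\phi(\xi+h)\le e^{\norm h^2/2}\norm\phi_{L_2}\le C\E\phi(\xi)$. The other inequality follows by symmetry.

(b) Theorem~\ref{thm:conc} and Fact~\ref{fact}(a), applied to $\tilde\psi(w+\cdot)$, bound the $L_q$ norm of $\norm{\nabla^2\tilde\psi(w+\xi)}_F$ by $\ell s_P(w)$. The same bound holds for $\psi$, since the Frobenius norm is monotone on positive semidefinite matrices. Fact~\ref{fact}(b) then bounds the gradient noise. Conclude with Fact~\ref{fact}(c) and Markov's inequality.

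(c) Let $X=I-P'^{-1}$ and $\xi_t\sim\mathcal N(0,I-tX)$. The difference equals $\frac12\int_0^1\tr(X\,\E\nabla^2\psi(w+\xi_t))\,dt$. With $\tilde\psi$ in place of $\psi$, the integrand is a polynomial in $t$ of degree at most $k$ that is nonnegative on $[0,1]$. Its integral is therefore at least $c$ times its value at $0$.

(d) By Fact~\ref{fact}(a), w.h.p.\ every sampled $\xi$ has $\psi(\pm\xi)\le\ell$, and hence $\norm\xi_K\le\ell$. Apply Lemma~\ref{lem:poly}(b).
\end{proof}

We fix the batch size so that the bound in (b) is at most $s_P(w)/100$. Then $P'=\Shrink(w,P,\lambda)$ satisfies, w.h.p.,
\begin{equation}\label{eq:gain}
\psi_P(w)-\psi_{P'}(w)\ge c\,\frac{s_P(w)^2}{s_P(w)+\lambda}.
\end{equation}
Indeed, when $P=I$ we have $P'-I\preceq I$, so $I-P'^{-1}\succeq(P'-I)/2$. Now use (c) and $\inner{\hat S,S}\ge0.99\norm S_F^2$.

\begin{lemma}\label{lem:round}
With $\tilde O(n^{1/3})$ oracle calls one can find, w.h.p., a matrix $P_0\succeq\Lambda^{-C}I$ such that $\psi_{P_0}(0)\le1$ and $\norm h_{P_0}^2\le\ell n\norm h_K^2$ for all $h$.
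\end{lemma}
\begin{proof}
Start from $P=\Lambda^{-C}I$, chosen so that $\norm h_P\le\norm h_K$. Then $\psi_P(0)$ is at most a known power of $\Lambda$. It suffices to pass from $\psi_P(0)\le2\theta$ to $\psi_P(0)\le\theta$ for $O(\log\Lambda)$ successive values $\theta\ge1$.

Let $\lambda=\theta n^{-1/3}$. In one \emph{round}, we first apply $\Shrink(0,P,\lambda)$ for as long as a batch reports $|\hat S|_P>\lambda$. By \eqref{eq:gain}, this happens at most $Cn^{1/3}$ times over all rounds with this $\theta$. Afterwards $s_P(0)\le2\lambda$, so a sample of size $\ell n^{1/3}$ satisfies $\sqrt n\,|\hat S-S|_P\le\theta/4$, where $S=\nabla^2\psi_P(0)$. With this sample we end the round by moving to $P'=P+4n\hat S/\theta$.

In coordinates where $P=I$, Gaussian integration by parts gives $\tr S=\E\inner{\nabla\psi(\xi),\xi}\ge\psi_P(0)$. Therefore
\[
\tr\big((I-P'^{-1})S\big)\ge\tr S-\tr(P'^{-1}\hat S)-\sqrt n\norm{\hat S-S}_F\ge\psi_P(0)-\theta/2 .
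\]
By Lemma~\ref{lem:sample}(c), a constant number of rounds achieves $\psi_P(0)\le\theta$.

Finally, $K\subseteq K(\psi/\theta)$, so Lemma~\ref{lem:sample}(d) for $\psi/\theta$ gives $\hat S[h,h]\le\ell\theta\norm h_K^2$. On $K$, each shrink thus increases $\norm h_P^2$ by at most $\ell n^{1/3}$, and the last step of each round increases it by at most $\ell n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
We choose $\delta$ small in terms of $\rho$ and $\delta'$, and we choose $\kappa$ last. The factors $\ell$ in the error estimates below do not depend on $\kappa$. Define the convex function $\Psi_P(w)=\E D(w+\xi,u^*)\ge D(w,u^*)$ and the potential
\[
\mathcal E=\Gamma\,\Psi_P(w)+\tfrac\mu2\norm{v-u^*}_P^2 .
\]
The function $\Psi_P$ differs from $\psi_P$ by an affine function that does not depend on $P$. By convexity and Lemma~\ref{lem:poly}(a), $\Psi_{P_0}(u^*)\le\psi_{P_0}(u^*)\le C_\rho$. Since $P\succeq P_0/\delta$, Lemma~\ref{lem:poly}(a) gives $\Psi_P(u^*)\le C_\rho\delta$ throughout. Since $\mu=1/(\kappa^5n)$, initially $\mathcal E\le C_\rho\delta$.

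We analyze the first $C_\delta T$ iterations, stopping the analysis if $\mathcal E$ exceeds $1$ after a move or a shrink, or if a sampling estimate fails. Until then $\Gamma\le2$, $\gamma(\alpha)\le2/T$, and $\norm w_K\le C_\rho/\delta$ by Lemma~\ref{lem:poly}(c).

\emph{Search.} Let $\chi$ be $\hat\chi$ with the exact derivatives of $\psi_P$ in place of $\hat G$ and $\hat S$. Resolvents are nonexpansive, so
\[
\alpha\norm{u(\alpha,G)-u(\alpha,G')}_P\le(2T/\kappa)\norm{G-G'}_{P^{-1}}.
\]
Hence $|\hat\chi-\chi|\le\chi/100$. The quantities $w,v,P,P^{-1}$ and the first three derivatives of $\psi_P$ along the search segment are bounded by $\Lambda^C$. So is $u(\alpha,G)$, because $u^*$ solves the same inclusion with $(v,G)$ replaced by $(u^*,\nabla\psi(u^*))$. The resolvents $J_\gamma$ of a maximal monotone operator satisfy
\begin{equation}\label{eq:res}
\norm{J_{\gamma'}v-J_\gamma v}\le|1-\gamma'/\gamma|\,\norm{v-J_\gamma v},
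\end{equation}
which we apply here in the metric $P$. It follows that $\chi$ is $\Lambda^C$-Lipschitz. Bisection maintains $\chi\le0.51$ at its left endpoint and $\chi\ge0.99$ at its right endpoint, so it ends after $O(\log\Lambda)$ trials. The chosen $\alpha$ has $\chi(\alpha)\ge0.49$, and also $\chi(\alpha)\le1.02$ unless $\alpha=0$.

\emph{Move.} Suppose $\alpha>0$, and denote the new values by $w'$ and $\Gamma'$. We have $w'-\hat w=\alpha(u-v)$, which has $P$-norm at most $2$, and $s_P(\hat w)\le2/T$. Also $w'=(1-\alpha)w+\alpha u^*+\alpha(u-u^*)$. Lemma~\ref{lem:sample}(a) and convexity at $\hat w$ give
\[
\Gamma'\Psi_P(w')\le\Gamma\Psi_P(w)+\gamma\Psi_P(u^*)+\gamma\inner{\nabla\psi_P(\hat w)-\nabla\psi(u^*),u-u^*}+CT^{-3}\norm{u-v}_P^2 .
\]
Since $-\nabla\psi(u^*)\in\B(u^*)$, monotonicity of $\B$ gives
\[
\gamma\inner{\hat G-\nabla\psi(u^*),u-u^*}\le\tfrac\mu2\big(\norm{v-u^*}_P^2-\norm{u-u^*}_P^2-\norm{u-v}_P^2\big).
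\]
Let $e=\nabla\psi_P(\hat w)-\hat G$, so that $\norm e_{P^{-1}}\le1/T$. We use $CT^{-3}\le\mu/8$ and $\gamma\inner{e,u-v}\le\frac\mu8\norm{u-v}_P^2+2\gamma^2\norm e_{P^{-1}}^2/\mu$. With $u$ taking the place of $v$, the move changes $\mathcal E$ by at most
\begin{equation}\label{eq:move}
-\tfrac\mu4\norm{u-v}_P^2+C_\rho\delta\gamma+\frac C{\kappa T}+\gamma\inner{e,v-u^*}.
\end{equation}

\emph{Shrink.} The new vector $v'$ minimizes $\norm{\cdot-u}_P^2+\norm\cdot_{P'-P}^2$. Hence $\norm{v'-u^*}_{P'}^2\le\norm{u-u^*}_P^2+\norm{u^*}_{P'-P}^2$. By Lemma~\ref{lem:sample}(d), $\mu\norm{u^*}_{P'-P}^2\le\mu\ell T\le\ell/(\kappa T)$. By \eqref{eq:gain}, the shrink changes $\mathcal E$ by at most
\begin{equation}\label{eq:shrink}
-c\delta\,\frac{s_P(w')^2}{s_P(w')+1/T}+\frac\ell{\kappa T}.
\end{equation}

\emph{Summation.} The batch for the move is drawn after $\alpha$ is chosen, so the last terms of \eqref{eq:move} are martingale differences. Since $\norm{v-u^*}_P\le\sqrt{2/\mu}$, their $L_q$ norms are at most $CT^{-2}\mu^{-1/2}=C/\sqrt{\kappa T}$. By Fact~\ref{fact}(c), w.h.p.\ all their partial sums are at most $\ell/\sqrt\kappa$. For large $\kappa$, the potential plus the magnitudes of all leading negative terms in \eqref{eq:move} and \eqref{eq:shrink} so far therefore stays below $C_\rho\delta<1$. In particular, w.h.p.\ the analysis is never stopped.

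In each iteration, one of the three entries of $\chi(\alpha)$ is at least $0.49$.
\begin{itemize}
\item If it is the first, $\Gamma$ grows by a factor of at least $1+c/T$. This happens $O(T\log(1/\delta))$ times.
\item If it is the second, $s_P(w')\ge c/T$ by Lemma~\ref{lem:sample}(a). The first term of \eqref{eq:shrink} is then at most $-c\delta/T$, so this happens $O(T/\delta)$ times.
\item If it is the third, $\norm{u-v}_P\ge cT$. The first term of \eqref{eq:move} is then at most $-c\kappa/T$, so this happens $O(T)$ times.
\end{itemize}
Thus the loop ends within $C_\delta T$ iterations, with $D(w,u^*)\le C_\rho\delta$. Lemma~\ref{lem:poly}(c) gives $\norm{w-u^*}_K\le\delta'$. Finally, $w$ is a convex combination of points of $\mathcal U$.
\end{proof}

\subsection{Proof of the concentration inequality (Theorem~\ref{thm:conc})}\label{sec:conc}
Consider tensors in $H_0\otimes(\R^n)^{\otimes j}$, where $2\le j\le k$ and $H_0$ is any Euclidean space. Number the slots $0,\dots,j$. A \emph{cut} is a nonempty proper subset $A$ of $[j]=\{1,\dots,j\}$. The \emph{$A$-flattening} of $W$ is the matrix whose rows are indexed by the slots in $A$ and whose columns are indexed by all other slots. Let $\norm W_A$ be its operator norm. A cut $B$ \emph{crosses} $A$ if $A\cap B$, $A\setminus B$ and $B\setminus A$ are all nonempty.

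\begin{lemma}\label{lem:cross}
Suppose that the nonzero singular values of the $A$-flattening of $Y$ are at least $\tau$, and that its row space contains the row space of the $A$-flattening of $W$. If $B$ crosses $A$, then $\norm W_B\le\norm W_{A\setminus B}\norm Y_{B\setminus A}/\tau$.
\end{lemma}
\begin{proof}
Write $W=\sum_iU_i\otimes V_i$, where the $V_i$ are the right singular vectors of $Y$ with nonzero singular value. Label the groups of slots $A\cap B$, $A\setminus B$, $B\setminus A$ and the rest by $1,2,3,4$. View $U_i$ as a matrix indexed by $(1,2)$ and $V_i$ as one indexed by $(3,4)$. For matrices $X,X'$ of unit Frobenius norm, indexed by $(1,3)$ and $(2,4)$,
\[
\inner{W,X\otimes X'}=\sum_i\inner{U_iX',XV_i}\le\Big\|\sum_iU_i^\top U_i\Big\|^{1/2}\Big\|\sum_iV_iV_i^\top\Big\|^{1/2}.
\]
The first factor is $\norm W_{A\setminus B}$. The Gram matrix of the $(B\setminus A)$-flattening of $Y$ is $\sum_i\sigma_i^2V_iV_i^\top$ with all $\sigma_i\ge\tau$, which bounds the second factor.
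\end{proof}

The next lemma is a tensor analogue of the existence of pendant pairs for symmetric submodular functions \cite{Quey}. Lemma~\ref{lem:cross} plays the role of the uncrossing inequality for cuts.

\begin{lemma}\label{lem:pendant}
If $\norm Q_F=1$, there are distinct $a,b\in[j]$, a subspace $E\subseteq\R^n$ of some dimension $m$, and a tensor $W$ whose slot $b$ lies in $E$, such that
\[
\norm W_F\le1,\qquad\inner{Q,W}\ge c(\log2n)^{-j},\qquad\norm W_B\le C/\sqrt m
\]
for every cut $B$ that contains exactly one of $a,b$.
\end{lemma}
\begin{proof}
We first split $Q$ into pieces. Start with $Z=Q$ and set $\eta=2^{-j-2}$. A \emph{sweep} sets $\tau=\max_B\norm Z_B$ and $\tau_A=\eta^{j-|A|}\tau$, and visits all cuts in order of nondecreasing size. At $A$, it removes from $Z$ the part $Y$ of the $A$-flattening with singular values above $\tau_A$.

Let $t_B=\tau_B$ for visited cuts and $t_B=\tau$ for the others. We claim that after $i$ visits,
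\[
\norm Z_B\le(1+2\eta)^it_B\le2t_B\qquad\text{for all }B.
\]
Consider the visit to $A$. The claim is immediate for $B=A$. If $B$ does not cross $A$, then both $Y$ and $Z-Y$ arise from $Z$ by an orthogonal projection on one side of the $B$-flattening, so their $B$-norms are at most $\norm Z_B$. If $B$ crosses $A$, then $A\setminus B$ has been visited, and Lemma~\ref{lem:cross} together with the previous case gives
\[
\norm Y_B\le\norm Z_{A\setminus B}\norm Z_{B\setminus A}/\tau_A\le2\eta\norm Z_{B\setminus A}.
\]
Since $t_{B\setminus A}\le t_B$, the claim follows.

Each sweep therefore at least halves $\tau$. As $\norm Z_F\le\sqrt n\norm Z_{\{1\}}$, after $O(\log2n)$ sweeps we have $\norm Z_F\le1/2$. So some removed piece $Y$ has $\inner{Q,Y}\ge c/\log2n$. It satisfies $\norm Y_F\le1$. With the $A$ and $\tau$ of its removal, its nonzero $A$-singular values are at least $c\tau$, and $\norm Y_B\le4\tau$ for all $B$.

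If $A=\{b\}$, take $W=Y$, any $a\ne b$, and let $E$ be the column space of the $A$-flattening. Then $m\le C/\tau^2$, as required. This covers $j=2$.

Otherwise we use induction on $j$. Let $\mathcal V$ be the row space of the $A$-flattening of $Y$, and project $Q$ onto $\mathcal V\otimes(\R^n)^{\otimes A}$. This space contains $Y$, so the projection has norm at least $c/\log2n$. Normalize it and apply the lemma with $H_0=\mathcal V$. We get $a,b\in A$ and a tensor $W$ that meets all requirements for the cuts $B\subset A$. Any other cut $B$ separating $a$ from $b$ crosses $A$, and $A\setminus B$ also separates them. Lemma~\ref{lem:cross} gives $\norm W_B\le C\norm W_{A\setminus B}\le C/\sqrt m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
Let $S=\nabla^2f(\xi)$ and $Q_j=\E\nabla^jf(\xi)$. The Hermite expansion gives
\[
N^2:=\E\norm S_F^2=\sum_{j=2}^k\norm{Q_j}_F^2/(j-2)!\,.
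\]
Assume $N>0$ and choose $j$ with $\norm{Q_j}_F\ge cN$. If $j=2$ we are done. Otherwise apply Lemma~\ref{lem:pendant} to $Q_j/\norm{Q_j}_F$, with $H_0=\R$.

Write $\xi=(\xi_1+\dots+\xi_{j-2})/\sqrt{j-2}$ with independent standard Gaussians $\xi_i$. Contract these with the slots of $W$ other than $a,b$. The result is a matrix $X$ with rows indexed by slot $a$ and columns by slot $b$. It satisfies $X=X\Pi$, where $\Pi$ projects onto $E$. Since $Q_j$ is symmetric, integration by parts gives $\inner{Q_j,W}=(j-2)^{(j-2)/2}\,\E\inner{S,X}$. Since $S\succeq0$, we have $\inner{S,X}^2\le\tr(\Pi S)\tr(SXX^\top)$. Two more applications of Cauchy--Schwarz give
\begin{equation}\label{eq:self}
cN(\log2n)^{-j}\le\big(\sqrt m\,\norm{Q_2}_F\big)^{1/2}\,N^{1/2}\,\big(\E\tr(XX^\top XX^\top)\big)^{1/4}.
\end{equation}

By Wick's formula, the last expectation is a sum of $3^{j-2}$ contractions of four copies of $W$. In one such term, each Gaussian slot pairs the copies as slot $a$ does, as slot $b$ does, or in the third way. Merge the slots of the first kind into the row index. Let $B$ consist of $b$ and the slots of the second kind, and merge these into the column index. The remaining slots index a family of matrices $W_i$, and the term equals
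\[
\sum_{i,i'}\tr(W_iW_{i'}^\top W_iW_{i'}^\top)\le\sum_{i,i'}\norm{W_iW_{i'}^\top}_F^2=\Big\|\sum_iW_i^\top W_i\Big\|_F^2\le\norm W_B^2\norm W_F^2\le\frac Cm .
\]
The powers of $m$ in \eqref{eq:self} cancel, which leaves $N\le C(\log2n)^{2j}\norm{Q_2}_F$.
\end{proof}

\section{Instantiating the higher-order method (for every $p$)}\label{sec:inst}
After rescaling, every proximal step of our method has the following form. Note that the Hessian of $g$ may be very large.

\begin{lemma}\label{lem:local}
Suppose that $g$ is $1$-strongly convex in $x$ and $1$-strongly concave in $y$ on $\R^n$, with $L_p\le1$. Let $\Z$ be nonempty, closed and convex with diameter at most $2$, and suppose $\norm{\nabla^jg}\le\Lambda^C$ on $\Z$ for $2\le j\le p$. For any $\zeta\ge\Lambda^{-C}$, w.h.p.\ $\tilde O(n^{1/3})$ oracle calls suffice to find a point of $\Z$ within distance $\zeta$ of the solution $z^*$.
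\end{lemma}

\subsection{Reduction to a convex function}
For $z=(x,y)$ and $u=(u_x,u_y)$, define
\[
\varphi_z(u)=g(x+u_x,y)-g(x,y+u_y)-\inner{F(z),u}+\norm u^k .
\]
An oracle call to $\varphi_z$ costs two calls to $g$. We have $\nabla^2\varphi_z(u)\succeq(1+\norm u^{2p-2})I$. Replacing $g$ by its degree-$p$ Taylor polynomial at $z$ changes this Hessian by at most $\norm u^{p-1}\le\frac12(1+\norm u^{2p-2})$. Thus $\varphi_z/\Delta$ is polynomial-like whenever $z\in\Z$ and $\Lambda^{-C}\le\Delta\le\Lambda^C$. Although $\varphi_z$ ignores the coupling between the players, it controls how that coupling varies.

\begin{lemma}\label{lem:mixed}
For such $z$ and $\Delta$, let $K=K(\varphi_z/\Delta)$. If $\norm u_K,\norm{u'}_K\le\rho$, then for all $a,b$,
\[
|\inner{(\nabla F(z+u)-\nabla F(z))a,b}|\le C_\rho\Delta\norm a_K\norm b_K,\qquad
\nabla^2\varphi_{z+u}(u')[a,a]\le C_\rho\Delta\norm a_K^2 .
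\]
\end{lemma}
The proof is in Appendix~\ref{app}.

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $V(z)=\varphi_{z^*}(z-z^*)$. This function is convex, and $\frac12\norm{z-z^*}^2\le V(z)\le\Lambda^C$ on $\Z$. For $z\in\Z$, optimality of $z^*$, strong convexity-concavity and the diameter bound give
\begin{equation}\label{eq:V}
\inner{F(z),z-z^*}\ge g(x,y^*)-g(x^*,y)\ge V(z)-\norm{z-z^*}^k\ge cV(z).
\end{equation}
It suffices to turn a point $z_0\in\Z$ with $V(z_0)\le\Delta$ into one with $V\le\Delta/2$, and to repeat this $O(\log\Lambda)$ times.

Lemmas~\ref{lem:poly}(c) and~\ref{lem:mixed}, applied with center $z^*$, give $\varphi_{z_0}(z^*-z_0)\le C_0\Delta$. Translate so that $z_0=0$, divide $F$ and $V$ by $\Delta$, and set $\psi=\varphi_{z_0}/\Delta$ and $J=\nabla F(0)$. Then $D(z^*,z_0)\le C_0$. We run mirror descent with a small constant step $\eta$. Let $\bar z$ be the zero of
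\[
z\mapsto\nabla\psi(z)-\nabla\psi(z_i)+\eta\big(F(z_i)+J(z-z_i)\big)+N_\Z(z),
\]
and use Lemma~\ref{lem:main} to find $z_{i+1}\in\Z$ with $\norm{z_{i+1}-\bar z}_K\le\eta^2$. The three-point identity gives
\begin{equation}\label{eq:three}
\eta\inner{F(z_i)+J(\bar z-z_i),\bar z-z^*}\le D(z^*,z_i)-D(z^*,\bar z)-D(\bar z,z_i).
\end{equation}

Assume inductively that $D(z^*,z_i)\le C_0+1$. Then $\norm{z^*}_K,\norm{z_i}_K\le C$ by Lemma~\ref{lem:poly}. Write
\[
F(z_i)+J(\bar z-z_i)=F(z^*)+J(\bar z-z^*)+\big(F(z_i)-F(z^*)-J(z_i-z^*)\big).
\]
The first two terms on the right have nonnegative inner product with $\bar z-z^*$. By Lemma~\ref{lem:mixed}, the left side of \eqref{eq:three} is therefore at least $-C\eta\norm{\bar z-z^*}_K$. For small $\eta$, Lemma~\ref{lem:poly}(a,c) now gives $\norm{\bar z}_K\le\rho$, with $\rho$ independent of $\eta$. This justifies the use of Lemma~\ref{lem:main}.

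Let $t=\norm{\bar z-z_i}_K$. Combining \eqref{eq:V}, \eqref{eq:three}, Lemma~\ref{lem:mixed} and Lemma~\ref{lem:poly}(c), we get
\[
c\eta V(\bar z)\le D(z^*,z_i)-D(z^*,\bar z)+C\eta t-ct^k.
\]
Here $C\eta t-ct^k\le C\eta^{1+1/k}$. By Lemmas~\ref{lem:poly}(b) and~\ref{lem:mixed}, both $D(z^*,\cdot)$ and $V$ are $C$-Lipschitz in $\norm\cdot_K$ on $(\rho+1)K$. Hence
\[
c\eta V(z_{i+1})\le D(z^*,z_i)-D(z^*,z_{i+1})+C\eta^{1+1/k}.
\]
Run $\lceil\eta^{-1-1/(2k)}\rceil$ steps. The errors sum to at most $C\eta^{1/(2k)}\le1$, which closes the induction. The average of the new iterates has $V\le C\eta^{1/(2k)}\le1/2$.
\end{proof}

\subsection{Outer loop and binary search}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $A=F+N_\Z$, let $z^*$ be a solution within $R$ of $z_{\rm in}$, and set
\[
M=1+\big\lceil(32L_pR^{p+1}/\eps)^{2/(3p-1)}\big\rceil,\qquad r=R/M^{3/2}.
\]
We maintain $a\in A(z)$ with $\norm a\le\omega$, starting from $z=z_{\rm in}$, $a=F(z)$ and $\omega=\Lambda\eps/R$. Each stage halves $\omega$, and we stop once $\omega\le\eps/(2R)$. We first treat Lemma~\ref{lem:local} as exact.

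\emph{One stage.} Let $z_0$ be the current point, and set
\[
\nu=\frac\omega{16R},\qquad A_\nu=A+\nu(\cdot-z_0),\qquad\bar\gamma=\frac1{\nu M}.
\]
A step of size $\gamma$ replaces $(z,a)$ by $z^+=(I+\gamma A_\nu)^{-1}z$ and $a^+=(z-z^+)/\gamma\in A_\nu(z^+)$. The point $z^+$ is a resolvent of $A$ at a convex combination of $z$ and $z_0$, so all iterates stay within $R$ of $z^*$. Strong monotonicity of $A_\nu$ gives
\begin{equation}\label{eq:diss}
\norm a^2\ge\norm{a-a^+}^2+(1+2\nu\gamma)\norm{a^+}^2.
\end{equation}
Let $e(\gamma)=\norm{z^+-(z-\gamma a)}=\gamma\norm{a-a^+}$. Then $e(\gamma)\le\gamma\omega$, and $e$ is $2\omega$-Lipschitz by \eqref{eq:res}. If $e(\bar\gamma)\le r/2$, we take $\gamma=\bar\gamma$. Otherwise we bisect $[r/(8\omega),\bar\gamma]$ to find $\gamma$ with $e(\gamma)\in[r/4,r/2]$, which takes $O(\log2M)$ trials.

A step of the second kind has $\norm{a-a^+}\ge\omega/(64\sqrt M)$, so by \eqref{eq:diss} there are $O(M)$ of them. After $3M$ steps of the first kind, $\norm a\le\omega/5$. We then end the stage with $a-\nu(z-z_0)\in A(z)$, whose norm is at most $\omega/5+\omega/8<\omega/2$.

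\emph{One trial.} The point $z^+$ is the solution on $\Z$ for the function $\gamma g$ plus a known $1$-strongly convex-concave quadratic. We solve this problem on the intersection of $\Z$ with the ball of radius $r$ around $z-\gamma a$. If the intersection is empty, then $e(\gamma)>r$. Otherwise the restricted solution equals $z^+$ when $e(\gamma)\le r$, and lies on the sphere when $e(\gamma)>r$. It thus tells the search all it needs. Rescale lengths by $1/r$ and values by $1/r^2$. The Lipschitz constant of the $p^{th}$ derivative becomes
\[
\gamma L_pr^{p-1}\le\frac{16L_pR^p}{\omega M^{(3p-1)/2}}\le1,
\]
and the derivatives of orders $2,\dots,p$ are at most $\Lambda^C$ on the ball. So Lemma~\ref{lem:local} applies. There are $\tilde O(M)$ trials in total, each using $\tilde O(n^{1/3})$ oracle calls.

\emph{Errors.} Let $(z^\circ,a^\circ)$ be the exact result of a step from the previous computed point. The computed pair satisfies $\norm{z-z^\circ}\le\zeta r$ and $\norm{a-a^\circ}\le8\zeta\omega$, since $\gamma\ge r/(8\omega)$. Apply strong monotonicity to consecutive exact pairs. As $\nu\gamma\le1$, inequality \eqref{eq:diss} holds up to an additive $C\zeta\omega^2$. The distance bound grows by $\zeta r$ per step, and the tests on $e$ are accurate to $C\zeta\sqrt M\,r$. These errors add over $\tilde O(M)$ steps, so for $\zeta=\Lambda^{-C}$ the slack above absorbs them. The final point lies in $\Z$, within $\zeta r$ of a point at which $A$ has an element of norm at most $\eps/(2R)$. Since $R\norm F+R^2\norm{\nabla F}\le C\Lambda\eps$ in this region, it is an $\eps$-solution.
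\end{proof}

\section{Lower bounds}\label{sec:lower}
We use Nesterov's chain function \cite{Nes} and mask its undiscovered links with a Gaussian tensor. Hiding a polynomial signal behind a fixed random tensor was also used in \cite{HZ2}, for nonconvex first-order lower bounds. Let $\Sym^d$ denote symmetric tensors with the Frobenius inner product, and let $\Pi_U$ denote orthogonal projection onto $U$. For queries $x_1,\dots,x_t$, put
\[
U_t=\operatorname{span}\{\Sym(x_s^{\otimes(d-2)}\otimes e\otimes e'):s\le t,\ e,e'\in\R^n\}.
\]
For $Q\in\Sym^d(\R^n)$, the projection $\Pi_{U_t}Q$ determines the value, gradient and Hessian of $\inner{Q,x^{\otimes d}}$ at these queries.

\begin{lemma}\label{lem:leak}
Fix $x_1,\dots,x_t$ with $t^2\le n$. If $b\sim\mathcal N(0,I/n)$, then $\E\norm{\Pi_{U_t}b^{\otimes d}}_F^2\le Ct^2n^{2-d}$.
\end{lemma}
\begin{proof}
Let $X$ be the span of the queries, and write $b=b_X+b_\perp$. For $j=0,1,2$, let $V_j\subseteq\Sym^{d-j}(X)$ be spanned by the symmetrized products of some $x_s^{\otimes(d-2)}$ with $2-j$ basis vectors of $X$. Sorting by the number of factors in $X^\perp$ gives
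\[
\norm{\Pi_{U_t}b^{\otimes d}}_F^2=\sum_{j=0}^2\binom dj\norm{\Pi_{V_j}b_X^{\otimes(d-j)}}_F^2\norm{b_\perp}^{2j}.
\]
The space $V_j$ has dimension at most $t^{3-j}$, and every flattening of every $Y\in V_j$ has rank at most $Ct^{3-j}$. The singular value decomposition across the first $i$ slots shows that the $i$-fold partial trace satisfies $\norm{\tr^iY}_F^2\le Ct^{3-j}\norm Y_F^2$. These partial traces are, up to constants, the Hermite coefficients of $\inner{Y,\xi^{\otimes(d-j)}}$. Hence $\E\inner{Y,b^{\otimes(d-j)}}^2\le Ct^{3-j}n^{j-d}\norm Y_F^2$. Sum over an orthonormal basis of $V_j$, and use the independence of $b_X$ and $b_\perp$. The $j^{th}$ term has expectation at most $Ct^{6-2j}n^{j-d}\le Ct^2n^{2-d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $m$ be even. Given $a_1,\dots,a_m\in\R^n$ and $W\in\Sym^d(\R^n)$, set $a_{m+1}=0$, $b_i=a_i-a_{i+1}$, and
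\[
f(x)=\frac1d\inner{Q,x^{\otimes d}}+C_1\sigma\sqrt n\norm x^d-\inner{a_1,x},\qquad Q=\sum_{i=1}^mb_i^{\otimes d}+\sigma W .
\]
Let $\Z$ be the ball of radius $2m^{3/2}$ around $z_{\rm in}=0$, with $R=4m^{3/2}$ and $\eps=m/4$. Call the instance \emph{good} if the singular values of $[a_1\cdots a_m]$ lie in $[1/2,2]$ and $\norm W\le C_1\sqrt n$. In a good instance, the sum of the two terms containing $\sigma$ is convex and lies between $0$ and $2C_1\sigma\sqrt n\norm x^d$. We will ensure that
\begin{equation}\label{eq:small}
2C_1\sigma\sqrt n\,(2m^{3/2})^d\le m/20.
\end{equation}
Good instances then satisfy Assumption~\ref{as} with $L_p=0$ and $\Lambda\le n^C$.

In a good instance, some $x\in\Z$ has $\inner{a_i,x}=m+1-i$ for all $i$. Hence $\min_\Z f\le-(1-1/d)m+m/20$. On the other hand, $a_1=a_{m/2+1}+\sum_{i\le m/2}b_i$ and $s^d/d-s\ge-(1-1/d)$, so
\[
f(x)\ge-(1-1/d)m/2-\inner{a_{m/2+1},x}.
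\]
Every $\eps$-solution has $f(x)\le\min_\Z f+\eps$, and therefore
\begin{equation}\label{eq:need}
\inner{a_{m/2+1},x}>m/20.
\end{equation}

\emph{Deterministic algorithms.} Take $d=4$, $\sigma=0$ and $m=2\lfloor n/4\rfloor$. Consider an algorithm with $m/2$ queries, and call its output $x_{m/2+1}$. After seeing $x_t$, choose a unit vector $a_t$ orthogonal to $x_1,\dots,x_t$ and to the earlier $a_i$. Choose the remaining $a_i$ orthonormal and orthogonal to all of these. Since $\inner{b_i,x_t}=0$ for $i\ge t$, the answer at $x_t$ depends only on $a_1,\dots,a_t$, so the construction is consistent. The output violates \eqref{eq:need}.

\emph{Randomized algorithms.} Let the $a_i\sim\mathcal N(0,I/n)$ be independent, and let $W$ be an independent standard Gaussian in $\Sym^d(\R^n)$. Set $\sigma=C_2m^2n^{1-d/2}$. Condition \eqref{eq:small} reads $m^{(3d+2)/2}\le cn^{(d-3)/2}$, so we may take $m$ of order $n^{(d-3)/(3d+2)}$. By standard net arguments, for large $C_1$ the instance is good with probability $1-o(1)$.

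Fix the random bits of an algorithm with $m/2$ queries. Let $\Pi_t=\Pi_{U_t}-\Pi_{U_{t-1}}$, where $U_0=\{0\}$. We strengthen the oracle so that it answers query $t$ with $a_1$ and $\Pi_tQ$. We compare this with an \emph{ideal} run, in which $\Pi_tQ$ is replaced by $\Pi_t(\sum_{i<t}b_i^{\otimes d}+\sigma W)$. In the ideal run, $U_t$ is independent of $a_t,\dots,a_m$, and the output is independent of $a_{m/2+1}$. Since $m^{3/2}\le\sqrt n$, the ideal output lies in $\Z$ and satisfies \eqref{eq:need} with probability $o(1)$.

In either run, given the $a_i$ and the past, $\Pi_tW$ is a standard Gaussian on the range of $\Pi_t$. By the chain rule, the Kullback--Leibler divergence between the joint laws of the $a_i$ and the transcript is
\begin{align*}
\mathrm{KL}(\text{ideal}\,\|\,\text{real})
&=\frac1{2\sigma^2}\,\E_{\rm ideal}\sum_{t\le m/2}\Big\|\Pi_t\sum_{i\ge t}b_i^{\otimes d}\Big\|_F^2\\
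&\le\frac m{2\sigma^2}\sum_{i=1}^m\E_{\rm ideal}\norm{\Pi_{U_{\min\{i,m/2\}}}b_i^{\otimes d}}_F^2
\le\frac{Cm^4n^{2-d}}{\sigma^2}=\frac C{C_2^2},
\end{align*}
where we used independence and Lemma~\ref{lem:leak}. For large $C_2$, Pinsker's inequality bounds the total variation distance by $0.1$. Averaged over good instances and over its random bits, the algorithm therefore succeeds with probability at most $0.1+o(1)<2/3$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:mixed}}\label{app}
We use one fact about polynomials in two variables.
\begin{lemma}\label{lem:plane}
A convex-concave polynomial $e(s,t)$ on $\R^2$ that vanishes on both axes is a constant multiple of $st$.
\end{lemma}
\begin{proof}
Write $e=st\,h(s,t)$ with $h$ a polynomial. By convexity, $e/s=th$ is nondecreasing in $s$, so $t\,\partial_sh\ge0$. By concavity, $s\,\partial_th\le0$. The angular derivative $s\,\partial_th-t\,\partial_sh$ is therefore nonpositive. It integrates to zero around every circle centered at the origin, so both of its terms vanish identically. Hence $h$ is constant.
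\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mixed}]
The convex set $K$ is invariant under $(u_x,u_y)\mapsto(\pm u_x,\pm u_y)$, so it contains its projections onto the two blocks. Every $u\in K$ has $\frac12\norm u^2+\norm u^{2p}\le\Delta$, and hence $\norm u^{p+1}\le\Delta$ and $\norm u^k\le\Delta$.

Fix $u\in K$, and let $\tilde g$ be the degree-$p$ Taylor polynomial of $g$ at $z$. Let $e(s,t)$ be $\tilde g(x+su_x,y+tu_y)/\Delta$ with the monomials $1,s,t,st$ deleted. Taylor's theorem and the definition of $K$ give $|e(s,0)|+|e(0,s)|\le C$ for $|s|\le1$. Convexity-concavity of $g$ gives, on all of $\R^2$,
\[
\partial_s^2e\ge-(|s|+|t|)^{p-1},\qquad\partial_t^2e\le(|s|+|t|)^{p-1}.
\]
These conditions bound the coefficients of $e$ by a constant depending only on $p$. Otherwise, take a sequence of such polynomials with unbounded coefficients, normalize, and pass to a limit. The limit is nonzero and convex-concave, vanishes on both axes, and has no $st$ term, contrary to Lemma~\ref{lem:plane}.

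Thus $|\nabla^jg(z)[u]^j|\le C\Delta$ on $K$ for $3\le j\le p$. By polarization, $|\nabla^jg(z)[a_1,\dots,a_j]|\le C\Delta\prod_i\norm{a_i}_K$. Now let $\norm u_K\le\rho$ and expand $\nabla^2g$ at $z$. The remainder at $[a,b]$ is at most $\norm u^{p-1}\norm a\norm b\le\rho^{p-1}\Delta\norm a_K\norm b_K$. Therefore
\[
|(\nabla^2g(z+u)-\nabla^2g(z))[a,b]|\le C_\rho\Delta\norm a_K\norm b_K .
\]
The first claim follows from the sign invariance of $K$.

For the second claim, $\nabla^2\varphi_{z+u}(u')$ consists of two diagonal blocks of $\pm\nabla^2g$, evaluated at points of $z+2\rho K$, and the Hessian of $\norm\cdot^k$ at $u'$. The last display compares the two blocks with $\nabla^2\varphi_z(0)$, which Lemma~\ref{lem:poly}(b) bounds by $C\Delta\norm a_K^2$. The remaining term is at most $C\norm{u'}^{k-2}\norm a^2\le C_\rho\Delta\norm a_K^2$.
\end{proof}

\end{document}
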